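\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega_{(p)}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Rae}{\R_{\mathrm{an,exp}}}

\title[A de Rham theorem for $L^p$ cohomology]{A de Rham theorem for the $L^p$ cohomology of bounded definable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a de Rham theorem for the $L^p$ cohomology of bounded subanalytic manifolds which is valid for every $p\in(1,\infty)$. Integration identifies this cohomology with the dual of a finite dimensional rational homology group, built on families of chains whose mean mass has an $L^q$ density. The theorem holds more generally for all the manifolds and all the weights definable in $\Rae$, where bi-Lipschitz triviality fails. We derive that there are only finitely many critical exponents, that Lefschetz duality and the Hodge theorem hold, and that a definable manifold, even unbounded, carries only finitely many independent $L^2$ harmonic forms.
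\end{abstract}

\maketitle

\section{introduction}

Let $M$ be an oriented submanifold of $\R^n$, let $1<p<\infty$, and set $q=p/(p-1)$. A measurable form $\omega$ on $M$ is $L^p$ if
$$|\omega|_p:=\Big(\int_M|\omega|^p\,w^p\,dvol_M\Big)^{1/p}<\infty .$$
Here $w$ is a positive continuous function, the {\bf weight}; the reader may take $w=1$. The $L^p$ forms whose weak exterior derivative is $L^p$ make up a complex $\Om^\bullet(M)$. Its cohomology $H^\bullet_{(p)}(M)$ is the {\bf $L^p$ cohomology of $M$}.

If $M$ is bounded and subanalytic, these groups depend on $p$ and on the metric shape of the singularities of $cl(M)$. The purpose of this paper is to say what they compute. We work with the sets and functions {\bf definable} in the o-minimal structure $\Rae$, which is generated by the globally subanalytic sets and the exponential \cite{DMM}.

The answer is a homology theory whose chains move. A {\bf moving chain} is a definable family $(c_\sigma)$ of rational chains of $M$, parameterized by a cube. For $w=1$, its norm is the $L^q$ norm of the density of its mean mass. It is {\bf $p$-allowable} if it is a limit of compactly supported moving chains which stay bounded in norm together with their boundaries. These chains give rise to rational vector spaces $I^{(p)}H_j(M)$, whose definition involves only chains and volumes (section \ref{s_allow}).

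\begin{thm}\label{t_derham}
Let $M$ be a bounded oriented definable manifold with a definable weight, and let $1<p<\infty$. The spaces $I^{(p)}H_j(M)$ are finite dimensional, and integration induces isomorphisms
$$H^j_{(p)}(M)\simeq \mathrm{Hom}(I^{(p)}H_j(M);\R).$$
\end{thm}

Thus a closed $L^p$ form has an $L^p$ primitive as soon as its periods vanish on finitely many definable families of cycles, and $L^p$ cohomology has a natural rational structure.

The first theorem of this kind is due to Cheeger, who related the $L^2$ cohomology of metrically conical spaces to intersection homology \cite{C}. Other exponents were studied on cones and horns in \cite{BGM,W,Y}. Arbitrary subanalytic singularities were reached by Valette. He proved that the $L^1$ cohomology of $M$ is its singular cohomology \cite{V2}, and that the $L^\infty$ cohomology of a pseudomanifold is its intersection cohomology in the maximal perversity \cite{V1}. He later extended these theorems, together with Lefschetz duality and a Hodge decomposition, to $p$ close to $1$ and to $p$ large \cite{V3,V4} (see also \cite{S}, and \cite{G,VV} for functions).

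These works leave out the intermediate exponents, such as $p=2$, for which the groups are not topological invariants. They also rely on the Lipschitz geometry of polynomially bounded structures. In $\Rae$, the graph of $(t,u)\mapsto t^u$ already has a continuum of Lipschitz types along an edge. Our proof uses no Lipschitz trivialization, and it is uniform in families.

\begin{thm}\label{t_family}
Let $(M_s)$ be a definable family of bounded oriented manifolds with weights.
\begin{enumerate}
\item The function $(s,p)\mapsto\dim H^j_{(p)}(M_s)$ is definable and takes finitely many values. In particular, for a given manifold, it jumps at only finitely many exponents.
\item There are constants $N$ and $C$, independent of $s$ and $p$, with the following property. The closed $L^p$ forms on $M_s$ contain a subspace of codimension at most $N$ in which every form $\omega$ has a primitive $\eta$ with $|\eta|_p\le C\,\mathrm{diam}(M_s)\,|\omega|_p$.
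\end{enumerate}
\end{thm}

Set $\delta M=cl(M)\setminus M$. As in \cite{V2}, the {\bf Dirichlet cohomology} $H^\bullet_{(q)}(M;\delta M)$ is the cohomology of those forms of $\Omega_{(q)}^\bullet(M)$, for the weight $1/w$, that can be integrated by parts against all the elements of $\Om^\bullet(M)$.

\begin{cor}\label{c_dual}
Let $M$ be as in Theorem \ref{t_derham}, of dimension $m$. For every $p\in(1,\infty)$, the operator $d$ has closed range and integration is a perfect pairing between $H^j_{(p)}(M)$ and $H^{m-j}_{(q)}(M;\delta M)$. For $p=2$, every class has a unique harmonic representative.
\end{cor}

Harmonic means here in the kernel of $d$ and of its Hilbert adjoint. If $M$ is unbounded, the range of $d$ need not be closed. The quotient of the closed forms by its closure is the {\bf reduced $L^p$ cohomology}.

\begin{cor}\label{c_unb}
The reduced $L^p$ cohomology of an oriented definable manifold, bounded or not, is finite dimensional for every definable weight and every $p\in(1,\infty)$. In particular so is the space of $L^2$ harmonic forms.
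\end{cor}

This applies to all smooth oriented real affine varieties, and to the Witten Laplacian of any polynomial potential.

\subsection*{Decomposition of the diagonal.}
All these results come from an identity between moving chains of $M\times M$:
$$\Delta=\pa H+\sum_{i=1}^l e_i\times c_i ,$$
where the mean \emph{mass} of $H$ is the kernel of a bounded operator on $L^p$. Bounds on masses survive when a family of chains is swept out at bounded speed, and a definable family moves at bounded speed most of the time. This lets us pass from the spheres of $M$ to its shells without comparing the metrics of two spheres.

Several ingredients are classical. Averaging over deformations goes back to de Rham and to Federer and Fleming \cite{FF}, and homotopy operators are viewed as currents of $M\times M$ in \cite{HL}. The norm of a moving chain is dual to Fuglede's modulus \cite{F}, which is related to Sobolev cohomology on Lipschitz manifolds in \cite{KP}. The closest ancestors of the allowable chains are the shadow forms of \cite{BGM} and the metric homology of \cite{BB}.

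\subsection*{Content of the paper.}
Section \ref{s_fam} gathers what we need on definable families. Section \ref{s_cor} sets up a calculus of moving chains and states the decomposition theorem. We treat the interval in section \ref{s_int} and prove the decomposition theorem in section \ref{s_diag}. The above results are derived in section \ref{s_proof}. We end with an example.

\subsection*{Notations and conventions.}
All the sets, maps, chains and weights are definable; the differential forms are not. A manifold is an oriented $C^2$ submanifold of a Euclidean space, with a weight. We use freely cell decomposition, definable choice and uniform finiteness \cite{D}.

\emph{All the data depend on a parameter $s$}, which ranges over a definable set and includes $p$. Everything we construct has to depend definably on $s$, and we may cut the parameter set into finitely many pieces without notice. A {\bf constant} is independent of $s$, and ``boundedly many'' means at most a constant number. We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\sim g$ if $f\lesssim g\lesssim f$.

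\section{On definable families}\label{s_fam}

\subsection{Chains.}
A {\bf $k$-chain} is a finite rational combination of currents of integration on bounded oriented definable $C^1$ manifolds of dimension $k$. We write $|Z|$ for the mass measure of $Z$, and say that $Z$ is {\bf carried} by a set if $|Z|$ is. In a definable family of chains, the multiplicities range over a finite set.

Stokes' formula holds for chains, by $C^1$ triangulation \cite{CP}. Boundaries, products, linear images, restrictions and generic slices of definable families of chains are definable families of chains, since their multiplicities are signed counts of sheets. The masses are bounded if the supports are uniformly bounded \cite{YC}. The space of linear relations between finitely many chains is determined by the vectors of multiplicities that occur. It therefore depends definably on the parameters and takes finitely many values.

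Let $\rho$ be a $C^1$ function and let $(Z_r)$ be a family of $k$-chains, with $Z_r$ carried by $\{\rho=r\}$. Its {\bf sweep} is the $(k+1)$-chain $\widehat Z$ obtained by orienting the union of the $Z_r$ so that its generic slices are the $Z_r$. The generic slices of $\pa\widehat Z+\widehat{\pa Z}$ vanish, so this chain is carried by finitely many levels of $\rho$. We call these levels the {\bf jumps} of the family.

If $(Z_\ep)_{\ep>0}$ has uniformly bounded supports, then $Z_\ep$ converges weakly to a chain as $\ep\to0$, and the limit depends definably on the other parameters. Indeed, by Stokes' formula, the limit is up to sign the part of the boundary of the sweep of $\{\ep\}\times Z_\ep$ that lies over $0$.

\begin{lem}\label{l_cube}
Let $U\subset\R^N$ be a fixed cube and let $X_s\subset U$ be a definable family. There is a constant $k$ such that, when $U$ is cut into $k^N$ equal cubes, more than half of them miss the frontier of $X_s$. Consequently:
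\begin{enumerate}
\item if $X_s$ has at most half the volume of $U$, one of the small cubes misses $X_s$;
\item a definable function of $(s,\sigma)$, $\sigma\in U$, with finitely many values is independent of $\sigma$ on one of the small cubes, for a suitable constant $k$.
\end{enumerate}
\end{lem}
\begin{proof}
A definable family of sets of dimension less than $N$ meets $O(k^{N-1})$ of the cubes \cite[Chapter 5]{YC}. For (2), apply this to the union of the frontiers of the level sets.
\end{proof}

We refer to the use of (2) as {\bf shrinking the cube}. The next lemma is a form of Yomdin's quantitative Sard theorem \cite{YC}. The {\bf logarithmic measure} on $(0,\infty)$ is $dr/r$.

\begin{lem}\label{l_sard}
Let $\rho$ be a positive $C^1$ function on a $C^1$ submanifold $Z\subset\R^N$, with $|z|\lesssim\rho(z)$. For $\Lambda$ large, the set of the values taken by $\rho$ on $\{|\nabla\rho|<1/\Lambda\}$ has logarithmic measure $\lesssim1/\Lambda$.
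\end{lem}
\begin{proof}
Regard $\Lambda$ as a parameter. The set consists of boundedly many points and intervals, over each of which $\rho$ has a $C^1$ section $\gamma$ with monotone coordinates and with values in $\{|\nabla\rho|<1/\Lambda\}$. We have $|\gamma'|>\Lambda$. If $[a,b]$ lies in such an interval and $b\le2a$, then $\Lambda(b-a)\le\mathrm{length}\,\gamma([a,b])\lesssim a$.
\end{proof}

\subsection{Approximate primitives.}
The following lemma is the only place where we use more about $\Rae$ than its o-minimality and the definability of $\exp$. The argument is a parametric version of asymptotic integration in Hardy fields \cite{R}.

\begin{lem}\label{l_prim}
Let $f$ be a positive continuous function on a compact interval $J$. There is a continuous definable function $G$ on $J$ such that $G'\sim f$ outside a finite set. In particular, there is a definable map $\tau:(0,1)\to J$ which sends the Lebesgue measure to a measure of density $\sim f/\int_Jf$.
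\end{lem}
\begin{proof}
We obtain $\tau$ by inverting $G$. To construct $G$, it is enough to cut $J$ into boundedly many intervals and to achieve $|G'|\sim f$ on each of them. Define inductively
$$u_0=t,\qquad f\,dt=g_k\,du_k,\qquad u_{k+1}=\log|g_k|,\qquad \kappa_k=du_{k+2}/du_{k+1}.$$
If some $g_k$ is constant on an interval, we stop there and take $G=g_ku_k$.

By \cite{DMM}, $f(s,t)$ is piecewise a composition of globally subanalytic functions, $\exp$ and $\log$. Let $Y(s,t)\in\R^l$ list $s$, $t$ and all the intermediate terms of this composition. By the chain rule, the globally subanalytic functions of $Y$ are piecewise stable under $\pa/\pa t$. Hence all the $g_k$ are such functions. By the preparation theorem \cite{LR}, finitely many nonvanishing globally subanalytic functions of $l$ variables are piecewise equivalent, in absolute value, to monomials with rational exponents in the same $l$ functions. Any $l+1$ vectors of exponents are dependent. So on each of finitely many pieces there are rational numbers $n_0,\dots,n_l$, not all zero, such that
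$$v:=\textstyle\sum_{k=0}^l n_ku_{k+1}\quad\text{satisfies}\quad |v|\lesssim1 .$$
Fix a small constant $\eta>0$. After cutting $J$, our functions are $C^1$ and monotone, and one of the following cases holds on each interval.

\emph{First case: $\eta\le|\kappa_k|\le3$ for some $k\le l$.} As $dg_{k+1}=\kappa_kf\,dt$, we take $G=g_{k+1}$.

\emph{Second case: $|\kappa_k|\ge3$ for some $k\le l$.} Set $\ell=g_{k+1}/g_k=du_k/du_{k+1}$, so that $d\ell=(\kappa_k-1)du_k$. Let $c$ be the limit of $u_k$ at the end of the interval where $|\ell|$ is smaller. Then $|u_k-c|\le|\ell|/2$. We take $G=g_k\cdot(u_k-c)$, for which $dG=(1+(u_k-c)/\ell)f\,dt$.

\emph{Third case: $|\kappa_k|\le\eta$ for all $k\le l$.} Let $k$ be the first index with $n_k\ne0$. If $\eta$ is small enough, $|dv|\sim|du_{k+1}|$. Thus $|d\log|g_{k+1}||\lesssim|dv|$. Since $v$ is monotone and bounded, $|g_{k+1}|$ is equivalent to its value $c$ at the midpoint. We take $G=cv$.
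\end{proof}

We call such a map $\tau$ a {\bf moving point of density $f$}.

\section{Moving chains}\label{s_cor}

\subsection{Correspondences.}
Let $X$ and $Y$ be bounded manifolds. We denote both weights by $w$.

\begin{dfn}
A {\bf correspondence} of degree $k$ from $Y$ to $X$ is a definable family $A=(A_\sigma)_{\sigma\in U}$ of chains of dimension $\dim X-k$ carried by $X\times Y$, where $U$ is a cube. The coordinates of $\sigma$ are its {\bf variables}. Its {\bf norm} is
$$\|A\|:=\sup\ \frac1{vol(U)}\int_U\int h(x)g(y)\,d|A_\sigma|(x,y)\,d\sigma,$$
over the Borel functions $g,h\ge0$ with $\|wg\|_{L^p(Y)}\le1$ and $\|h/w\|_{L^q(X)}\le1$.
\end{dfn}

Families that agree for almost every $\sigma$ are identified, and dummy variables may be added. Shrinking the cube multiplies norms by at most a constant. If $\|A\|<\infty$, each box $Q\subset U$ defines a bounded operator $A_Q$ of degree $k$ on $L^p$ forms by
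$$\int_XA_Q\omega\wedge\beta=\frac1{vol(Q)}\int_QA_\sigma\big(\omega(y)\wedge\beta(x)\big)\,d\sigma .$$
These operators determine $A$, by Lebesgue's differentiation theorem.

The diagonal of $X$ gives $\Id$. The part of the diagonal lying over a set $V$, which may depend on $\sigma$, is denoted $\one_V$. Regard the point as a manifold of weight $1$. A {\bf moving chain} $c$ of $X$ is a correspondence from $X$ to the point, and a {\bf moving cochain} $e$ is a correspondence from the point to $X$. Thus $c_Q$ is a functional and $e_Q$ is an $L^p$ form.

\begin{lem}\label{l_comp}
Let $B$ and $A$ be correspondences of finite norm, from $Z$ to $Y$ and from $Y$ to $X$, having no variable in common. There is a correspondence $AB$ such that $(AB)_Q=A_QB_Q$ for all boxes $Q$, and $\|AB\|\lesssim\|A\|\,\|B\|$.
\end{lem}
\begin{proof}
We may assume that the cubes $U$ and $U'$ have volume $1$. The total spaces $\mathbf A\subset U\times X\times Y$ and $\mathbf B\subset U'\times Y\times Z$ are oriented manifolds with multiplicities. As the norms are finite, null subsets of $Y$ have null preimages in them. After removing nowhere dense subsets, both therefore project submersively to $Y$. Project the oriented manifold $\mathbf A\times_Y\mathbf B$ to $U\times U'\times X\times Z$, and let $AB$ be the family of its generic slices over $U\times U'$.

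Integration along the fibers over $y\in Y$ gives vector valued measures $T_A^y$ on $U\times X$ and $T_B^y$ on $U'\times Z$. By Fubini's theorem, the vector valued measure $(AB)_{\sigma,\sigma'}\,d\sigma\,d\sigma'$ is $\int_YT_B^y\wedge T_A^y$. This gives the first assertion. Given $g$ and $h$ of norm at most $1$, set $u(y)=\int h\,d|T^y_A|$ and $v(y)=\int g\,d|T^y_B|$. The measures $|T_A^y|\,dy$ and $|A_\sigma|\,d\sigma$ are comparable, so $\|u/w\|_{L^q}\lesssim\|A\|$. Similarly $\|wv\|_{L^p}\lesssim\|B\|$. The integral defining $\|AB\|$ is $\lesssim\int_Yuv$, and we conclude by H\"older's inequality.
\end{proof}

\emph{Products will only be formed between correspondences having no variable in common.} The terms of a sum may share variables. Note that a product $ce$ is a rational valued definable function with finitely many values, namely an intersection number.

For $A$ of degree $k$ we set $[d,A]:=(-1)^{k+1}\pa A$, the boundary being taken in $X\times\R^n\supset X\times cl(Y)$. We declare its norm infinite if it is not carried by $X\times Y$. On the smooth forms of $\R^n$, it acts as $dA-(-1)^kAd$. For moving chains $\pa c=cd$, and for moving cochains we write $de=[d,e]$.

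We say that $Y$ is {\bf regular} if it is the interior of a compact $C^2$ manifold with boundary to which the weight extends as a positive continuous function. The smooth forms of $\R^n$ are then dense in $\Om^\bullet(Y)$. Hence, if $A$ and $[d,A]$ have finite norm, $A_Q$ maps $\Om^\bullet(Y)$ to $\Om^\bullet(X)$ and its graded commutator with $d$ is $[d,A]_Q$.

In the sequel, an identity involving correspondences and $d$ means that the associated operators satisfy it on $\Om^\bullet$, for every box. We can therefore use the Leibniz rule. Such an identity implies the same identity between chains for almost every $\sigma$. The converse holds if the source is regular and all the terms, brackets included, have finite norm.

\begin{lem}\label{l_lim}
Let $(A^\ep)$ be a definable family of correspondences from $Y$ to $X$ with bounded norms. Let $A_\sigma$ be the restriction of $\lim_{\ep\to0}A^\ep_\sigma$ to $X\times Y$. Then $\|A\|\le\liminf\|A^\ep\|$, and $A^\ep_Q\omega\to A_Q\omega$ weakly for every $L^p$ form $\omega$.
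\end{lem}
\begin{proof}
For $g,h$ continuous with compact support, the inequality follows from the lower semicontinuity of mass and Fatou's lemma. It extends to lower semicontinuous functions by monotone convergence, and then to Borel functions. The convergence holds on continuous compactly supported forms since the masses are bounded, and in general by density.
\end{proof}

\subsection{Allowable chains.}\label{s_allow}
Let $M$ be a bounded manifold. In this subsection boundaries are taken in $M$.

\begin{dfn}
A moving chain $c$ of $M$ is {\bf $p$-allowable} if, for almost every $\sigma$,
$$c_\sigma=\lim_{\ep_1\to0}\cdots\lim_{\ep_l\to0}c^\ep_\sigma\quad\text{as currents on }M,$$
where $(c^\ep)$ is a definable family of moving chains, each carried by a compact subset of $M$, such that $\|c^\ep\|+\|\pa c^\ep\|$ is bounded.
\end{dfn}

Sums and boundaries of allowable chains are allowable. Stokes' formula holds for each $c^\ep$ by local smoothing, so Lemma \ref{l_lim} gives
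\begin{equation}\label{e_stokes}
c_Q(d\omega)=(\pa c)_Q(\omega),\qquad\omega\in\Om^\bullet(M).
\end{equation}

Take $U=(0,1)^N$, with $N$ arbitrary. Two families have the same {\bf germ} if they agree for $0<\sigma_N\ll\dots\ll\sigma_1\ll1$, that is, for all small $\sigma_1$, then all small $\sigma_2$, and so on. By o-minimality, exactly one set of any finite definable partition of $U$ contains this region, and this set has nonempty interior. The germs of $p$-allowable chains form a complex of $\Q$-vector spaces. We denote its homology by $I^{(p)}H_j(M)$. An allowable chain remains so if we set it to zero for $\sigma$ outside a definable set. Hence each class is represented by a family of cycles.

\subsection{Decompositions of the diagonal.}
A correspondence has {\bf finite rank} if it is a sum of boundedly many products $e_ic_i$ with
$$\|e_i\|\lesssim\lambda_i,\qquad\|c_i\|\lesssim1/\lambda_i,$$
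for some positive definable functions $\lambda_i$ of the parameter. An expression $\Pi+\Pi'd$, with $\Pi$ and $\Pi'$ of finite rank, is {\bf split} if the variables fall into two groups such that all its cochains depend only on the first and all its chains only on the second.

\begin{dfn}\label{d_dec}
Let $V$ be an open subset of a regular manifold $M$. A {\bf decomposition of the diagonal over $V$} is an identity between correspondences from $M$ to $V$,
\begin{equation}\label{e_dec}
\Id-[d,H]=\sum_ie_ic_i+\sum_k[d,e_kc_k],
\end{equation}
with boundedly many terms, such that $\|H\|\lesssim1$, $de_i=0$, $\pa c_i=0$, no cochain shares a variable with any chain, and
\begin{gather*}
\|e_i\|\lesssim w_i,\qquad\|c_i\|\lesssim1/w_i,\\
\|e_k\|\lesssim w_k,\quad\|\pa c_k\|\lesssim1/w_k,\qquad\|de_k\|\lesssim w_k',\quad\|c_k\|\lesssim1/w'_k,
\end{gather*}
for some positive definable functions $w_i,w_k,w'_k$ of the parameter.
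\end{dfn}

Since $[d,e_kc_k]=e_k\,\pa c_k+(de_k)c_k$, the right hand side has finite rank. A dilation of ratio $r$ multiplies the norm of a correspondence of degree $k$ of $M$ by $r^{-k}$. It therefore affects Definition \ref{d_dec} only through the bound on $H$.

\begin{thm}\label{t_diag}
If $M$ is regular and lies in the unit ball, its diagonal has a decomposition over $M$.
\end{thm}

The content of this theorem is that the constants do not depend on $s$. It is proved in section \ref{s_diag}, with the help of the following criterion.

\begin{lem}\label{l_normal}
Assume that $\Id-[d,H]=\Pi+\Pi'd$ over $V$, where $\|H\|\lesssim1$ and the right hand side is split. Then adding a finite rank term to $H$ gives a decomposition of the diagonal over $V$.
\end{lem}
\begin{proof}
Write the right hand side as $\sum_{i=1}^le_ic_i$, with $c_i=c_i'+\pa c_i''$, $\|e_i\|\lesssim\lambda_i$ and $\|c'_i\|+\|c''_i\|\lesssim1/\lambda_i$. We may assume $\lambda_1\ge\dots\ge\lambda_l$. Shrink the cube so that the linear relations among the $c_i,\pa c_i$, and those among the $e_i,de_i$, depend neither on $\sigma$ nor on $s$.

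Let $C_t$ be the $\Q$-span of the $c_i$ and $\pa c_i$ with $i\le t$. The $C_t$ form an increasing sequence of complexes. As $\pa c_i=\pa c_i'$, every fixed $c\in C_t$ can be written
$$c=c'+\pa c'',\qquad\|c'\|+\|c''\|\lesssim1/\lambda_t .$$
A filtered complex of finite dimension has a homogeneous basis, adapted to the filtration, made of unpaired cycles and of pairs $(c,\pa c)$ \cite{B}. Expand $\sum e_i\otimes c_i$ in such a basis of $C_l$. If a basis vector $c$ first appears in $C_t$, set $\lambda(c)=\lambda_t$. Its coefficient $e(c)$ is a combination of the $e_i$ with $i\ge t$, so that $\|e(c)\|\lesssim\lambda(c)$.

The chain $\sum e_ic_i$ is a cycle of $V\times\R^n$, and the product of chains is injective on tensors. Hence $de(c)=0$ if $c$ is unpaired, and $de(\pa c)=e(c)$ for a pair $(c,\pa c)$.

If $c$ is unpaired and $e=e(c)$, then $ec=ec'+[d,ec'']$, with $\pa c'=0$ and $\|ec''\|\lesssim1$. We add $ec''$ to $H$.

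For a pair, put $b=\pa c$ and $e=e(b)$. The pair contributes $[d,ec]$, and $\lambda(b)\ge\lambda(c)$. Set $\tilde c=c'-b''$. Then $\pa\tilde c=b'$, so $\|\tilde c\|\lesssim1/\lambda(c)$ and $\|\pa\tilde c\|\lesssim1/\lambda(b)$. Moreover
$$[d,ec]=[d,e\tilde c]+[d,\,eb''+(de)c''] .$$
The correspondence $eb''+(de)c''$ has norm $\lesssim1$, and we add it to $H$.
\end{proof}

\section{Homotopy operators on an interval}\label{s_int}

Let $I$ be an open interval of length $\lesssim1$. An {\bf elementary complex} on $I$ is either $\Om^\bullet(I)$ for a weight $w$, or the complex of the pairs $(\alpha,\beta)$ of forms, with respective weights $w_0$ and $w_1$, whose differential is
$$d(\alpha,\beta)=(d\alpha,\alpha-d\beta).$$
The weights are positive and continuous on $cl(I)$. In the second case, correspondences are matrices of correspondences of $I$.

\begin{pro}\label{p_int}
For any elementary complex and any $J=[a,b]\subset I$, there is a correspondence $K$ carried by $J\times J$ such that $\|K\|\lesssim1$ and $\one_J-[d,K]$ is a split expression $\Pi+\Pi'd$.
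\end{pro}
\begin{proof}
The statement is additive when $J$ is cut into boundedly many intervals. We may thus assume that the weights are monotone on $J$ and that $w_1-w_0$ has constant sign. Below, the cochains depend on moving points named $\xi$ and the chains on moving points named $\tau$, so all the expressions are split. We write $\delta_\xi$ for the Dirac $1$-form at $\xi$.

\emph{First case: one weight $w$.} Set $\mu=\|w\|_{L^p(J)}$ and $\nu=\|1/w\|_{L^q(J)}$. By Lemma \ref{l_prim} they are equivalent to definable functions. Let $\tau$ and $\xi$ be moving points of $J$ of densities $w^p$ and $w^{-q}$. Evaluation at $\tau$ has norm $\lesssim1/\mu$, and $\|\delta_\xi\|\lesssim1/\nu$. By symmetry we may assume $w$ increasing. Set $\chi=\one_{(a,\xi)}$ and
$$K\phi(t)=\chi(t)\int_J\phi-\one_J(t)\int_t^b\phi .$$
This vanishes at $a$ and $b$. For $1$-forms $\phi$ and functions $u$ we get
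$$\one_J\phi-dK\phi=\delta_\xi\int_J\phi,\qquad \one_Ju-Kdu=\one_J\,u(\tau)+\one_J\int_\tau^bdu-\chi\int_Jdu .$$
As $w$ increases, the proportion of the $\sigma$ for which $\xi>t$ is $\lesssim w(t)^{-q}/\nu^q$, and the proportion for which $\tau<t$ is $\lesssim w(t)^p/\mu^p$. So the cochain $\chi$ has norm $\lesssim1/\nu$ and the chain $[\tau,b]$ has norm $\lesssim1/\mu$. The cochain $\one_J$ has norm $\mu$ and the chain $J$ has norm $\nu$. Finally, the second term of $K$ has norm $\lesssim1$ because $w(t)\le w(t')$ for $t\le t'$. This gives all the required bounds.

\emph{Second case: $w_1\le w_0$.} Let $K_0$ and $K_1$ be the operators of the first case for $w_0$ and $w_1$. Set $K(\alpha,\beta)=(K_0\alpha,-K_1\beta)$. Then
$$[d,K](\alpha,\beta)=\big([d,K_0]\alpha,\ [d,K_1]\beta+(K_0-K_1)\alpha\big).$$
The formula defining $K_i$ is invariant under reflection of $J$, so $K_0-K_1=(\chi_0-\chi_1)\int_J$ whatever the monotonicities are. This product has norm $\lesssim1$ from the weight $w_0$ to the weight $w_1$, since $K_0$ and $K_1$ do. Its norm is the product of the norms of its two factors, so it has finite rank. The remaining terms involve $d\alpha$ and $d\beta=\alpha-(\alpha-d\beta)$, and they have the required form because $w_1\le w_0$.

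\emph{Third case: $w_1\ge w_0$.} The elements of degree $0$, $1$ and $2$ are written $u$, $(\phi,v)$ and $\psi$. Here $u,\phi$ have weight $w_0$ and $v,\psi$ have weight $w_1$. The differential sends $u$ to $(du,u)$ and $(\phi,v)$ to $\phi-dv$.

For $J'\subset J$ set $\mu(J')=\|w_1\|_{L^p(J')}$ and $\nu(J')=\|1/w_0\|_{L^q(J')}$. By Lemma \ref{l_prim} we may replace them by equivalent definable functions, continuous in the endpoints. If $\mu\nu(J)>1$, choose $J_0=[a,a']$ and $J_1=[b',b]$ on which $\mu\nu=1$, and moving points $\xi_i$ of $J_i$ of density $w_0^{-q}$. If $\mu\nu(J)\le1$, take $J_0=J_1=J$ and one such point $\xi_0=\xi_1$. Let $\tau_i$ be a moving point of $J_i$ of density $w_1^p$. Set $\chi_0=\one_{(a,\xi_0)}$, $\chi_1=\one_{(\xi_1,b)}$, and
$$L\phi(t)=\chi_0(t)\int_a^t\phi+\chi_1(t)\int_b^t\phi,\qquad Tu=\chi_0\,u(a)+\chi_1\,u(b).$$
Define
$$K(\phi,v)=(\one_J-\chi_0-\chi_1)v+L\phi,\qquad K\psi=(\one_J\psi-dL\psi,\ -L\psi).$$
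The norm of $L$ from $w_0$ to $w_1$ is $\lesssim\sum\mu\nu(J_i)\lesssim1$. For the weight $w_0$ we have $\|\delta_{\xi_i}\|\lesssim1/\nu(J_i)$, which bounds the terms $\delta_{\xi_0}\int_a^{\xi_0}\psi$ and $\delta_{\xi_1}\int_b^{\xi_1}\psi$ of $dL\psi$. Hence $\|K\|\lesssim1$.

From $Ldv=(\chi_0+\chi_1)v-Tv$, we find that $\one_J-[d,K]$ is given by
$$u\mapsto Tu,\qquad(\phi,v)\mapsto\big(\delta_{\xi_1}v(b)-\delta_{\xi_0}v(a),\ Tv\big),\qquad\psi\mapsto0 .$$
Now
$$v(a)=v(\tau_0)-\int_a^{\tau_0}\phi+\int_a^{\tau_0}(\phi-dv).$$
This functional is thus of the form $c'+c''d$, with norms $\lesssim1/\mu(J_0)+\nu(J_0)\lesssim1/\mu(J_0)$. Composing it with $d$ shows that $u\mapsto u(a)$ equals $c'd$. The same holds at $b$. The cochain $\chi_i$ has norm $\lesssim\mu(J_i)$ for both weights, which settles $Tu$ and $Tv$. If $\mu\nu(J_i)=1$, then $\|\delta_{\xi_i}\|\lesssim\mu(J_i)$ and we are done. Otherwise the remaining term is $\delta_{\xi_0}\big(\int_J\phi-\int_J(\phi-dv)\big)$, whose factors have norms $\lesssim1/\nu(J)$ and $\lesssim\nu(J)$.
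\end{proof}

\section{Decomposition of the diagonal}\label{s_diag}

We prove Theorem \ref{t_diag} by induction on $m=\dim M$, for all the definable families. If $m=0$, the diagonal is the sum of the boundedly many $\{x\}\times\{x\}$, and the values of the weight serve as $w_i$. Let now $m>0$, and let $M$ be regular and contained in the unit ball.

\subsection{Shells.}
For $x\in\R^n$ and $I\subset(0,\infty)$, set $\Sh_x(I)=\{y\in M:|y-x|\in I\}$.

\begin{lem}\label{l_shell}
We can attach definably to each $x\in\R^n$ boundedly many disjoint open intervals of $(0,\infty)$, the {\bf good intervals}, whose complement has logarithmic measure at most $1/100$, and which have the following property.

Let $\kappa\in(0,1/2]$ be a constant, $J=[a,b]$ with $b\lesssim1$, and $I=((1-\kappa)a,(1+\kappa)b)$. If $cl(I)$ lies in a good interval, there is a correspondence $H$ with $\|H\|\lesssim1$ such that
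\begin{equation}\label{e_shell}
\one_{\Sh_x(J)}-[d,H]=A+\Pi+\Pi'd ,
\end{equation}
where $\Pi+\Pi'd$ is split, $\|A\|\lesssim1$, $A$ is carried by $\Sh_x(I\setminus J)^2$, and $H,\Pi,\Pi'$ are carried by $\Sh_x(I)^2$. The same holds for the dilates of $M$, with the dilated good intervals.
\end{lem}
\begin{proof}
Add $x$ and $r$ to the parameters. For all but boundedly many $r$, the sphere of center $x$ and radius $r$ is transverse to $M$ and to its boundary. Its intersection $N_r$ with $M$ is then regular of dimension $m-1$. By induction and dilation, $N_r$ satisfies an identity (\ref{e_dec}) with $\|H_r\|\lesssim r$. Cut $(0,\infty)$ into boundedly many intervals on which the cube $U$ and the form of this identity do not change, and on which $w_i,w_k,w_k'$ are continuous in $r$.

On each interval and for each $\sigma$, sweep out the following families with respect to the distance $\rho$ to $x$: the $N_r$, the $H_r$, the chains and cochains of (\ref{e_dec}), their products, and the boundaries of all these. Call $r$ \emph{exceptional for $\sigma$} if it is a jump of one of these families, or a value taken by $\rho$ at a point of one of the sweeps where $|\nabla\rho|<1/\Lambda$. By Lemma \ref{l_sard}, these values have logarithmic measure $\lesssim1/\Lambda$. Fix a large constant $\Lambda$. By Fubini's theorem, the $r$ that are exceptional for more than half of the $\sigma$ have logarithmic measure at most $1/100$. By Lemma \ref{l_cube}, for every other $r$ there is a cube of a fixed grid for no point of which $r$ is exceptional. The good intervals are obtained by cutting the set of the $r$ which have such a cube according to the first one. We replace $U$ by this cube. The construction does not depend on the unit of length.

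Let $I$ be as in the statement. By the coarea formula, each sweep satisfies $|\widehat Z|\sim\int|Z_r|\,dr$ over $I$. This applies in particular to the volume of $M$. H\"older's inequality in $r$ then gives
\begin{equation}\label{e_hat}
\|\one_{\Sh_x(I')}\widehat H\|\lesssim\sup I'\qquad\text{for }I'\subset I.
\end{equation}
The graph of $\rho$ on $\widehat c_i$ is a correspondence $R_i$ from $M$ to $I$. The graph of $\rho$ on $\widehat e_i$ is a correspondence $E_i$ from $I$ to $\Sh_x(I)$. For the same reason, both have norm $\lesssim1$ if $I$ is given the weight $w_i(r)$. As there are no jumps, $[d,R_i]=0$ and $[d,E_i]=0$. The sweep of $e_ic_i$ is the fibered product $\pm E_iR_i$.

Similarly, $e_k$ and $c_k$ give correspondences $E_k$ and $R'_k$, of degrees $j$ and $-j-1$, say. Up to sign, $de_k$ and $\pa c_k$ give $E'_k:=(-1)^j[d,E_k]$ and $R_k:=[d,R_k']$. The maps
$$\omega\mapsto(R_k\omega,R'_k\omega),\qquad(\alpha,\beta)\mapsto E_k\alpha+E'_k\beta$$
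go to and from the elementary complex of weights $w_k,w'_k$. They have norm $\lesssim1$ and commute with $d$ up to $(-1)^j$. Their composite is $(-1)^j[d,E_kR'_k]$, which is up to sign the sweep of $[d,e_kc_k]$.

Let $R$ and $E$ be the resulting maps to and from the direct sum of all these elementary complexes. Sweeping out (\ref{e_dec}) and adjusting the orientations, we obtain
$$\Id-[d,\widehat H]=ER\qquad\text{over }\Sh_x(I).$$
Apply Proposition \ref{p_int} to each summand. With suitable signs, we get $K$ such that $[d,EKR]=\one_{\Sh_x(J)}ER-\Pi-\Pi'd$. Here $\Pi+\Pi'd$ is split, because $E$ and $R$ have no variable in common.

Finally let $\chi=\one_{\Sh_x((\tau,\tau'))}$, where $\tau$ and $\tau'$ are new variables, ranging over the middle thirds of the two components of $I\setminus J$. Then $H=\chi\widehat H+EKR$ satisfies (\ref{e_shell}) with
$$A=(\one_{\Sh_x(J)}-\chi)(\Id-ER)-[d,\chi]\widehat H .$$
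The inner and outer parts of $[d,\chi]$ have norms $\lesssim1/a$ and $\lesssim1/b$, so $\|A\|\lesssim1$ by (\ref{e_hat}). As $\widehat H$ and $ER$ only relate points at the same distance from $x$, $A$ is carried by $\Sh_x(I\setminus J)^2$.
\end{proof}

\subsection{Local homotopies.}
A {\bf local homotopy} at $(y,r)$ is a correspondence $H$ of $M$, carried by $B(y,Cr)^2$ for a constant $C$, such that $\|H\|\lesssim r$, $\|[d,H]\|\lesssim1$, and $\one_{B(y,r)}(\Id-[d,H])$ has finite rank. The set $S$ below plays the role of the zero dimensional stratum of a Lipschitz stratification.

\begin{lem}\label{l_local}
There are a set $S\ni0$ of boundedly many points, a number $\ep=\ep(s)\in(0,1)$ and a constant $\delta>0$ such that, if we set
$$\theta(y)=dist(y,S)+\ep,$$
there is a local homotopy at $(y,r)$ whenever $y\in cl(M)$ and $r\le\delta\,\theta(y)$.
\end{lem}
\begin{proof}
Suppose that $\Id-[d,H]$ has finite rank over $M\cap B(y,2r)$, where $\|H\|\lesssim r$ and $H$ is carried by $B(y,Cr)^2$. Then $\one_{B(y,\tau)}H$, with $\tau$ a new variable in $(r,3r/2)$, is a local homotopy. It is enough to find such an $H$ when $r\le\ep$, and when $r$ is at most a small constant times $dist(y,S)$.

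\emph{Small radii.} By compactness there is $\ep(s)>0$ with the following property. If $r\le\ep$, then $cl(M)\cap B(y,2r)$ has a neighborhood $O\subset B(y,Cr)$ in $cl(M)$ on which $w\sim w(y)$, and which a definable $2$-bi-Lipschitz $C^1$ chart identifies with a convex set containing a cube of side $\sim r$. The chart is a projection to a tangent space, followed if necessary by the flattening of the boundary. For $z$ in this cube, let $H_z$ be the chain parameterized by $(u,(1-t)u+tz)$, $u\in O$, $0<t<1$. This is the averaged cone operator (see \cite{IL}). With the right orientation, $\Id-[d,H]$ is $O\times\{z\}$ over $O\cap M$, which has finite rank. We get $\|H\|\lesssim r$ by changing variables in $u$ for $t\le1/2$ and in $z$ for $t\ge1/2$.

\emph{Other radii.} Let $L\ge1$ bound the number of components of the complement of the good intervals, and set $c=1/(20L)$. Call $(y,r)\in\R^n\times(0,\infty)$ \emph{bad} if there is no $x$ such that $t:=|x-y|\in[r,2r]$ and $[t-cr,t+cr]$ lies in a good interval of $x$.

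If $(y,r)$ is not bad, take $r$ as the unit of length and apply Lemma \ref{l_shell} to $J=[t-cr/2,t+cr/2]$. The term $A$ vanishes over the interior of $\Sh_x(J)$, which contains $M\cap B(y,cr/2)$. Lemma \ref{l_normal} thus provides a local homotopy at $(y,cr/4)$. It remains to find $S$ such that
\begin{equation}\label{e_bad}
dist(y,S)\lesssim r\qquad\text{for all bad }(y,r).
\end{equation}

We claim that, along a path of bad pairs with $r_0\le r\le1.1\,r_0$, the point $y$ stays at distance less than $r_0/4$ from its initial position $y_0$. Otherwise, stop the path when it first reaches a point $y_1$ at this distance. Let $x$ be on the line $y_0y_1$, at distance $1.5\,r_0$ from $y_0$ and $1.75\,r_0$ from $y_1$. Along the path, $|x-y|$ stays in $[r,2r]$ and takes all the values of $[1.5\,r_0,1.75\,r_0]$. All these values are then within $1.1\,cr_0$ of the complement of the good intervals of $x$. But the values with this property have measure at most $(0.02+2.2\,cL)r_0<r_0/4$. This proves the claim.

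For each $r$, the set of the $y$ for which $(y,r)$ is bad thus has boundedly many components, each of diameter at most $r/2$. Choose definably a point $y_i(r)$ in each. The maps $y_i$ are defined and continuous on boundedly many intervals, some of which may be points. On such an interval, the claim and a geometric series give $|y_i(r)-y_i(r')|\lesssim r$ for $r'<r$. Let $S$ consist of $0$ and of the limits of the $y_i$ at the left ends of these intervals. Then (\ref{e_bad}) holds.
\end{proof}

\subsection{Gluing.}
Let $\Sigma$ consist of $\ep$, of $1$, and of those numbers between them that are distances between two points of $S$ or ends of good intervals of points of $S$. It has boundedly many elements. Let $D$ (resp. $D^+$) be the set of the $y\in cl(M)$ such that $\theta(y)$ is within a factor $100$ (resp. $200$) of an element of $\Sigma$.

\begin{lem}\label{l_glue}
There is a correspondence $G$ such that $G$ and $P=\Id-[d,G]$ have norm $\lesssim1$, and such that $\one_DP$ and $P\one_D$ have finite rank.
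\end{lem}
\begin{proof}
Fix constants $0<\delta_1\ll\dots\ll\delta_{m+1}\ll\delta$. Starting from $P_0=\Id$, we construct $P_k=\Id-[d,G_k]$, with $\|G_k\|+\|P_k\|\lesssim1$, such that $P_k$ is carried by $\{|x-y|\le C'\delta_k\theta(x)\}$. The constant $C'$ will not depend on the $\delta_k$.

By definition of $\theta$ and $\Sigma$, we can cover $D^+$ by boundedly many balls $B(y_i,r_i/4)$, with $y_i\in D^+$ and $r_i=\delta_k\theta(y_i)$. Let $H_i$ be a local homotopy at $(y_i,r_i)$, in new variables. With further variables $\tau_i\in(r_i/4,r_i/2)$, let $\chi_i$ be the characteristic function of $B(y_i,\tau_i)\setminus\bigcup_{j<i}B(y_j,\tau_j)$. Then $\sum\chi_i=1$ on $D^+$. Balls that meet have comparable radii, so $\|[d,\chi_i]\|\lesssim1/r_i$. Set
\begin{align*}
P_k&=P_{k-1}-\Big[d,\sum\chi_iP_{k-1}H_i\Big]\\
&=P_{k-1}-\sum\chi_iP_{k-1}[d,H_i]-\sum[d,\chi_i]P_{k-1}H_i .
\end{align*}
This has the required norm and support. As $\delta_{k-1}\ll\delta_k$, we have $\chi_iP_{k-1}=\chi_iP_{k-1}\one_{B(y_i,r_i)}$. Hence $\chi_iP_{k-1}(\Id-[d,H_i])$ has finite rank, and modulo finite rank
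$$\one_{D^+}P_k\equiv-\sum[d,\chi_i]\,\one_{D^+}P_{k-1}\,H_i .$$
Multiplying by $[d,\chi_i]$ on the left and by $H_i$ on the right preserves finite rank. Moreover $[d,\chi_i]$ acts by exterior product with a $1$-form, and a product of $m+1$ such forms vanishes. So, for $P=P_{m+1}$, the correspondence $\one_{D^+}P$ has finite rank. Finally $P\one_D=\one_{D^+}P\one_D$, since $\theta$ is $1$-Lipschitz and $\delta_{m+1}$ is small.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t_diag}]
Let $r<r'$ be consecutive elements of $\Sigma$ with $r'>10^4r$. Then $(r,r')$ lies in a good interval of every point of $S$. Two points of $S$ are at distance at most $r$ or at least $r'$, so that $|x-x'|\le r$ is an equivalence relation on $S$. Pick a point $x$ in each class, and apply Lemma \ref{l_shell} with $J=[10r,r'/10]$ and $\kappa=1/2$. Do this for all such pairs $(r,r')$.

The shells $\Sh_x(I)$ so obtained are disjoint. Indeed, the distance to $S$ belongs to $(r,r')$ on such a shell, and its outer radius is less than $r'/2$. The shells $\Sh_x(J)$ contain all the points of $M$ where $20r\le\theta\le r'/20$. As $\ep\le\theta\le2$ on $M$, their complement lies in $D$. Adding up the identities (\ref{e_shell}), we get $H$ with $\|H\|\lesssim1$ and
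$$\Theta:=\Id-[d,H]=A+\Pi+\Pi'd,\qquad A=\one_DA\one_D,\qquad\|A\|\lesssim1,$$
where $\Pi+\Pi'd$ is split.

Let $(P,G)$ and $(\tilde P,\tilde G)$ be two copies of the pair given by Lemma \ref{l_glue}, in two new sets of variables. Then
$$P\Theta\tilde P=\Id-[d,\ G+P\tilde G+PH\tilde P],$$
and the correspondence in the bracket has norm $\lesssim1$. By Lemma \ref{l_normal}, it suffices to show that $P\Theta\tilde P$ is split. Put the variables of $P$ in the group of the cochains and those of $\tilde P$ in the group of the chains. Then $P\Pi\tilde P+P\Pi'\tilde Pd$ is split.

For the last term, write $P\one_D=\sum e_ic_i$ and $\one_D\tilde P=\sum\tilde e_k\tilde c_k$, with associated functions $\lambda_i$ and $\tilde\lambda_k$. We have
$$PA\tilde P=\sum_{i,k}n_{ik}\,e_i\tilde c_k,\qquad n_{ik}=c_iA\tilde e_k .$$
The $n_{ik}$ are definable functions with finitely many values. Shrinking the cube, we may assume that they are constants. By Lemma \ref{l_comp}, $|n_{ik}|\lesssim\tilde\lambda_k/\lambda_i$. So if $n_{ik}\ne0$, then $\|e_i\|\lesssim\tilde\lambda_k$, while $\|\tilde c_k\|\lesssim1/\tilde\lambda_k$. Hence $PA\tilde P$ has finite rank, and it is split for the same two groups of variables.
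\end{proof}

\section{Proof of the de Rham theorem}\label{s_proof}

Let $M$ be a bounded manifold, still depending on $s$. Translating and dilating, we may assume that it lies in the unit ball. By \cite{E}, there is a definable $C^2$ function $\varphi$ on $M$ within a factor $2$ of $\min(1,dist(\cdot,\delta M))$. As that theorem holds over every real closed field, $\varphi$ may be chosen definably in $s$. For $\ep$ small, $M^\ep=\{\varphi>\ep\}$ is regular. We apply Theorem \ref{t_diag} to this family, with $\ep$ among the parameters.

\begin{proof}[Proof of Theorem \ref{t_family} (2)]
Average (\ref{e_dec}) over the whole cube and normalize the terms. For $\omega$ closed we get $\omega=dH^\ep\omega+\sum_{i\le N}c_i^\ep(\omega)e_i^\ep$ on $M^\ep$, where the operator $H^\ep$, the functionals $c_i^\ep$ and the forms $e^\ep_i$ have norm $\lesssim1$. Take weak limits along a sequence $\ep\to0$. The desired subspace is the common kernel of the limit functionals.
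\end{proof}

\subsection{Passing to the limit in the chains.}
In this subsection the bounds may depend on $s$, but not on $\ep$. For $\ep$ small, the cube and the form of (\ref{e_dec}) do not change.

\begin{pro}\label{p_limit}
There are a correspondence $H$ and closed moving cochains $e_1,\dots,e_l$, all of finite norm, and $p$-allowable cycles $c_1,\dots,c_l$ sharing no variable with the $e_i$, such that
\begin{equation}\label{e_final}
\Id-dH-Hd=\sum e_ic_i\qquad\text{on }\Om^\bullet(M).
\end{equation}
They depend definably on $s$. Moreover, if $\gamma$ is a $p$-allowable chain in other variables, $\gamma H$ is $p$-allowable.
\end{pro}
\begin{proof}
The functions $w_i$, $w_k$, $w'_k$ and $w_k/w'_k$ have limits in $[0,\infty]$ as $\ep\to0$. If $w_k/w_k'$ stays bounded, so does $\|e_kc_k\|$, and we add this term to $H^\ep$. For each remaining $k$, at most one of $w_k,w'_k$ has a limit in $(0,\infty)$.

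Now apply Lemma \ref{l_lim}. A product $e_ic_i$, $e_k\,\pa c_k$ or $(de_k)c_k$ whose weight tends to $0$ or $\infty$ has limit zero, because one of its factors does. If $w_k$ has a limit in $(0,\infty)$, then $w'_k\to0$, so the limit of $e_k$ is closed. If $w'_k$ has a limit in $(0,\infty)$, then $w_k\to\infty$, so $\|\pa c_k\|\to0$. Thus each surviving term is the product of a closed cochain of finite norm and an allowable cycle. Testing the identity against forms with compact support in $M$, we get (\ref{e_final}).

Write $\gamma$ as an iterated limit of compactly supported $\gamma^t$. When $M^\ep$ contains the support of $\gamma^t$, the chain $\gamma^tH^\ep$ has compact support. Its boundary is $\gamma^t[d,H^\ep]-(\pa\gamma^t)H^\ep$. Both have bounded norm by Lemma \ref{l_comp}. By Lemma \ref{l_lim}, $\gamma H=\lim_t\lim_{\ep\to0}\gamma^tH^\ep$.
\end{proof}

\subsection{Periods.}
\begin{proof}[Proof of Theorems \ref{t_derham} and \ref{t_family} (1)]
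Shrink the cube so that the intersection numbers $n_{ik}=c_ie_k$ are constant, and identify it with $U=(0,1)^N$. Fix $j$ and keep only the terms of degree $j$, say $i=1,\dots,l$. By (\ref{e_final}), the composite
$$H^j_{(p)}(M)\to\R^l\to H^j_{(p)}(M),\qquad[\omega]\mapsto(c_{i,U}(\omega))_i,\quad(a_k)\mapsto\sum a_k[e_{k,U}],$$
is the identity. The first map is well defined by (\ref{e_stokes}). The composite in the other order has matrix $(n_{ik})$. So $\dim H^j_{(p)}(M)$ is the rank of this matrix, which is definable in $s$ and takes finitely many values. This proves Theorem \ref{t_family} (1).

Since $c_{i,U}(e_{k,Q})=n_{ik}$, the class of $e_{k,Q}$ does not depend on the box $Q$. Call it $[e_k]$. These classes span $H^j_{(p)}(M)$.

Let $\gamma=(\gamma_\sigma)$ be an allowable family of $j$-cycles. We place the variables of (\ref{e_final}) after those of $\gamma$. If $\omega$ is a closed $L^p$ form, $\int_{\gamma_\sigma}\omega$ is defined for almost every $\sigma$, because $\|\gamma\|<\infty$. By (\ref{e_stokes}), this function of $\sigma$ depends only on $[\omega]$, up to a null set. In particular the mean of $\gamma e_k$ over a box $Q'\times Q$, which is $\gamma_{Q'}(e_{k,Q})$, does not depend on $Q$. Hence $\gamma e_k$ is almost everywhere a function $n_k(\sigma)$, which is the period of $[e_k]$ on $\gamma_\sigma$. It is definable and takes finitely many rational values.

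It follows that the period of any class on $\gamma_\sigma$ agrees almost everywhere with a definable function having finitely many values. We integrate the class on the germ of $\gamma$ by taking the value of this function for $0<\dots\ll\sigma_2\ll\sigma_1\ll1$. By (\ref{e_stokes}), this defines a linear map
$$\psi:H^j_{(p)}(M)\to\mathrm{Hom}(I^{(p)}H_j(M);\R).$$

The period of $[\omega]$ on $c_{i,\sigma}$ is almost everywhere constant, since this is so for the $[e_k]$. It thus equals $c_{i,U}(\omega)$, and $\psi$ is injective.

By (\ref{e_stokes}) we have $\gamma dH=0$. Composing (\ref{e_final}) with $\gamma$ gives
$$\gamma=\pa(\gamma H)+\sum n_k(\sigma)\,c_k,$$
and $\gamma H$ is allowable. So if all the $[e_k]$ have period zero on the germ of $\gamma$, this germ is a boundary. In other words, the $\psi([e_k])$ embed $I^{(p)}H_j(M)$ in $\Q^l$. This space is therefore finite dimensional, and each of its homomorphisms to $\R$ is a real combination of the $\psi([e_k])$. Hence $\psi$ is onto.
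\end{proof}

\subsection{Duality and unbounded manifolds.}
\begin{proof}[Proof of Corollary \ref{c_dual}]
By (\ref{e_final}), the exact forms are the closed forms killed by finitely many continuous functionals. So $d$ has closed range. By definition, the Dirichlet complex is up to sign the adjoint of $\Om^\bullet(M)$. The duality then follows from the closed range theorem (compare \cite{GT}). For $p=2$, the harmonic forms are the orthogonal complement of the exact forms in the closed forms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c_unb}]
Apply Theorem \ref{t_family} (2) to the family $M\cap B(0,r)$, $r>0$. Let $F$ be a space of closed $L^p$ forms on $M$ of dimension $N+1$. For each $r$ there is $\omega_r\in F$ of norm $1$ which has on $M\cap B(0,r)$ a primitive $\eta_r$ with $|\eta_r|_p\lesssim r$. Let $\chi_r$ be a smooth function with support in $B(0,r)$, equal to $1$ on $B(0,r/2)$, with $0\le\chi_r\le1$ and $|d\chi_r|\lesssim1/r$. The exact forms $d(\chi_r\eta_r)$ are bounded in $L^p$ and agree with $\omega_r$ on $B(0,r/2)$. Along a sequence $r\to\infty$, the $\omega_r$ tend to some $\omega\in F$ of norm $1$, and the $d(\chi_r\eta_r)$ tend to $\omega$ weakly. So $\omega$ lies in the closure of the exact forms. The reduced cohomology thus has dimension at most $N$.
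\end{proof}

\section{An example.}

We illustrate the allowable chains on a horn, where the cohomology is classical \cite{C,Y}. Let $L$ be a compact manifold of dimension $m-1$ in the unit sphere. Let $f$ be a positive increasing definable $C^2$ function on $(0,1)$, with bounded derivative, tending to $0$ at $0$. Set $w=1$ and
$$M=\{(t,f(t)y):0<t<1,\ y\in L\}.$$
Let $z$ be a $j$-cycle which does not bound in $L$. We move it by small translations followed by the retraction onto $L$, so that its mean mass has bounded density. Placing it at a variable height $\tau\in(1/2,3/4)$, we get an allowable cycle $z_\tau$ of $M$. Set $\alpha=m-1-jp$.

If $\int_0^1f^\alpha<\infty$, the smooth closed $j$-forms of $L$ pull back to $L^p$ forms. One of them has a nonzero period on $z_\tau$, so this cycle is nonzero in $I^{(p)}H_j(M)$.

If the integral diverges, then $\alpha<0$. Let $\tau_\ep$ be a moving point of $[\ep,1/2]$ of density $f^\alpha$. It tends to $0$ with $\ep$. The cylinder $c^\ep$ over $z$ between the heights $\tau_\ep$ and $\tau$ satisfies
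$$\|c^\ep\|\lesssim\Big(\int_0^1f^{-\alpha/(p-1)}\Big)^{1/q}<\infty,\qquad\|z_{\tau_\ep}\|\lesssim\Big(\int_\ep^{1/2}f^\alpha\Big)^{-1/p}\to0 .$$
The cone over $z_\tau$ is therefore allowable, and $z_\tau$ bounds.

For $f(t)=t$, the cycle bounds exactly when $jp\ge m$, which is the perversity of \cite{BGM,Y}. For $f(t)=e^{-1/t}$, it bounds exactly when $jp>m-1$. Finally, we may take $f=t^u$ and regard $u\in(1,2)$ as one more coordinate of the manifold. The threshold then varies continuously along the edge $t=0$. By Theorem \ref{t_family}, the $L^p$ Betti numbers of this manifold are nevertheless finite, and they jump at only finitely many exponents.

\end{document}
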